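\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\title[Coarse geometry of noncommutative $L_p$-spaces]{The coarse and uniform classification of the $L_p$-spaces of injective factors}
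\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the noncommutative $L_p$-spaces of infinite dimensional injective factors up to uniform homeomorphism, up to coarse equivalence, and up to almost complete coarse equivalence of bounded subsets. For each $p\in[1,\infty)\setminus\{2\}$ there are exactly two classes. One consists of the Schatten class, and the other contains the $L_p$-spaces of all injective factors of types II and III. In particular, the $L_p$-space of the hyperfinite $\mathrm{II}_1$ factor is not determined by its uniform structure. The main step is a nonlinear reduction theorem: the $L_p$-space of any von Neumann algebra with separable predual is absorbed by the $L_p$-space of a $\mathrm{II}_1$ factor.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the nonlinear theory of operator spaces developed in \cite{BCD,BCDS,Braga,BO}. Its basic question is how much of the linear structure of a space can be recovered from its large scale geometry. Recall that the \emph{$n$-th amplification} of a map $f\colon X\to Y$ is the map $f_n\colon\M_n(X)\to\M_n(Y)$ which applies $f$ to each entry. Braga and Ch\'avez-Dom\'inguez proved that a map between operator spaces which fixes $0$ and has equi-coarse amplifications is $\R$-linear (\cite[Theorem 1.1]{BCD}). A nonlinear theory must therefore let the map vary with the size of the matrices.

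\begin{definition}[\cite{Braga}]\label{DefBraga}
Let $X$ and $Y$ be operator spaces. The \emph{bounded subsets of $X$ almost completely coarsely embed into $Y$} if there are maps $f^n\colon n\cdot B_X\to Y$ for which the maps $f^n_n\colon n\cdot B_{\M_n(X)}\to\M_n(Y)$ are equi-coarse embeddings. The \emph{bounded subsets of $X$ and $Y$ are almost completely coarsely equivalent} if there are bijections $f^n\colon X\to Y$ such that both $(f^n)_n$ and $((f^n)^{-1})_n$ restrict to such embeddings.
\end{definition}

In \cite{Braga,BO}, this equivalence is rigid on the classical spaces considered there: it determines $\mathrm{OH}$ and it separates the spaces $(R,C)_\theta$. The equivalent but nonisomorphic pairs of those papers are built for the purpose, as $\ell_1$-sums of renormed spaces. Similarly, the uniformly homeomorphic nonisomorphic Banach spaces of \cite{Ribe,AL,JLS,Kalton} are special constructions, whereas $\ell_p$, for $1<p<\infty$, is determined by its uniform structure (\cite{JLS}).

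We study these questions for the noncommutative $L_p$-spaces, with their natural operator space structures. \emph{All von Neumann algebras are assumed to have separable preduals.} We write $\cR$ for the hyperfinite $\mathrm{II}_1$ factor and $S_p=L_p(\cB(\ell_2))$ for the Schatten class. Our main result is the following.

\begin{theorem}\label{ThmClass}
Let $p\in[1,\infty)\setminus\{2\}$, and let $\cM$ and $\cN$ be infinite dimensional injective factors. The following are equivalent.
\begin{enumerate}
\item\label{I1} $L_p(\cM)$ and $L_p(\cN)$ are uniformly homeomorphic.
\item\label{I2} $L_p(\cM)$ and $L_p(\cN)$ are coarsely equivalent.
\item\label{I3} The bounded subsets of $L_p(\cM)$ and $L_p(\cN)$ are almost completely coarsely equivalent.
\item\label{I4} Either both $\cM$ and $\cN$ are of type $\mathrm I$, or neither is.
\end{enumerate}
\end{theorem}

The linear classification is different. Haagerup, Rosenthal and Sukochev showed that, for $1\leq p<2$, the $L_p$-space of an infinite von Neumann algebra does not isomorphically embed into that of a finite one (\cite{HRS}). By duality, two such spaces are not isomorphic for $2<p<\infty$ either. Moreover, the preduals of the injective factors of types $\mathrm{II}_\infty$ and $\mathrm{III}_1$ are not completely isomorphic, since only the second contains $\mathrm{OH}$ (\cite{JungeOH,PisierOH}). Theorem \ref{ThmClass} shows that the nonlinear geometry sees neither distinction.

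\begin{corollary}\label{CorR}
Let $p\in[1,\infty)\setminus\{2\}$, and let $\cM$ be an injective factor of type $\mathrm{II}_\infty$ or $\mathrm{III}$. Then
\begin{enumerate}
\item $L_p(\cM)$ and $L_p(\cR)$ are not isomorphic as Banach spaces,
\item they are uniformly homeomorphic, and
\item their bounded subsets are almost completely coarsely equivalent.\qed
\end{enumerate}
\end{corollary}

The equivalences come from a statement about arbitrary von Neumann algebras. Haagerup's reduction theorem approximates $L_p(\cM)$ by $L_p$-spaces of finite algebras (\cite{HJX}). If nonlinear maps are allowed, approximation can be replaced by an exact statement.

\begin{theorem}\label{ThmAbsorb}
For every von Neumann algebra $\cM$ there is a $\mathrm{II}_1$ factor $\cN$ such that, for all $p\in[1,\infty)\setminus\{2\}$,
\begin{enumerate}
\item $L_p(\cM\oplus\cN)$ and $L_p(\cN)$ are uniformly homeomorphic, and
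\item their bounded subsets are almost completely coarsely equivalent.
\end{enumerate}
If $\cM$ is injective, one can take $\cN=\cR$.
\end{theorem}

The two classes in Theorem \ref{ThmClass} are separated by the next result, which we prove in Section \ref{SecSchatten}. Its linear version is due to Arazy and Lindenstrauss (\cite{ArL}).

\begin{theorem}\label{ThmSchatten}
Let $p\in[1,\infty)\setminus\{2\}$. There is no coarse Lipschitz embedding of $L_p[0,1]$ into $S_p$, and the bounded subsets of $L_p[0,1]$ do not almost completely coarsely embed into $S_p$.
\end{theorem}

We now outline the proof of Theorem \ref{ThmAbsorb} for $1<p<2$. The space $L_p(\cM)$ consists of the fixed points of a flow on the measurable operators of a semifinite algebra $\cC$. For $r<p$, averaging this flow gives an exact sequence
\[0\longrightarrow L_p(\cM)\longrightarrow L_r(\cC)+L_2(\cC)\longrightarrow L_r(\cC)+L_2(\cC)\longrightarrow0 .\]
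The key point is that, as $r\to p$, these sequences have uniformly bounded sections which become additive in the limit. A Poisson construction transfers the resulting product decomposition to $L_r(\cN)$ for a finite algebra $\cN$, and the Mazur map brings it back to $L_p(\cN)$. The constants do not depend on $p$, and this yields the case $p=1$. For $p>2$ we use the dual sequence.

Several of the tools are borrowed. Gluing Mazur maps with converging exponents goes back to Ribe (\cite{Ribe}; see also \cite[Chapter 10]{BL}). The use of sections of quotient maps is Kalton's method (\cite{Kalton}), which Braga adapted to operator spaces (\cite{Braga}). The embedding of $L_r+L_2$ into the $L_r$-space of a probability space is from \cite{JMST}, and Junge used noncommutative Poisson processes to obtain linear embeddings (\cite{JungePoisson}).

We do not classify the $L_p$-spaces of type I algebras which are not factors. In particular, our results do not address the uniqueness of the uniform structure of $L_p[0,1]$ (\cite[Problem 1]{GLZ}).

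\section{Preliminaries}

\subsection{Coarse notions}
Maps $f^n\colon X_n\to Y_n$ between metric spaces are \emph{equi-coarse embeddings} if there are nondecreasing $\rho,\omega\colon[0,\infty)\to[0,\infty)$, with $\rho$ unbounded, such that
\[\rho(d(x,y))\leq d(f^n(x),f^n(y))\leq\omega(d(x,y))\]
for all $n$ and all $x,y\in X_n$. A single map is a \emph{coarse Lipschitz embedding} if this holds with $\omega(t)=Lt+L$ and $\rho(t)=\max\{t/L-L,0\}$ for some $L$. A \emph{coarse equivalence} is a coarse embedding whose range is $c$-dense for some $c<\infty$. Between Banach spaces, uniform homeomorphisms are coarse equivalences, and coarse equivalences are coarse Lipschitz embeddings (see \cite{BL,GLZ}).

\subsection{Noncommutative $L_p$-spaces}\label{SubLp}
We refer to \cite{Terp,FK,PX} for the following facts. If $(\cC,\tau)$ is semifinite and $x$ is $\tau$-measurable, $\mu_t(x)$ denotes the generalized singular values of $x$. They satisfy $\|x\|_q^q=\int_0^\infty\mu_t(x)^q\,dt$ and $\mu_{s+t}(x+y)\leq\mu_s(x)+\mu_t(y)$. Also, $(\int_0^s\mu_t(x)^q\,dt)^{1/q}$ is a norm for $s>0$ and $q\geq1$.

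The \emph{core} $\cC$ of a von Neumann algebra $\cM$ is its crossed product by a modular group. It is injective if $\cM$ is. It carries a faithful normal semifinite trace $\tau$ and a dual action $\theta$ with $\tau\circ\theta_t=e^{-t}\tau$. This action is strongly continuous on $L_q(\cC)=L_q(\cC,\tau)$ for $1\leq q<\infty$. Haagerup's space $L_p(\cM)$ consists of the $\tau$-measurable operators $x$ with $\theta_t(x)=e^{-t/p}x$ for all $t$, and
\begin{equation}\label{EqMu}
\mu_t(x)=t^{-1/p}\|x\|_p\quad\text{for all }x\in L_p(\cM)\text{ and }t>0.
\end{equation}
For semifinite $\cM$, this space is canonically isometric to the tracial one.

We identify $\M_n(L_p(\cM))$ with $L_p(\M_n\otimes\cM)$ as vector spaces, always using the unnormalized trace on $\M_n$. The core of $\M_n\otimes\cM$ is $\M_n\otimes\cC$. The natural operator space norms are given by
\begin{equation}\label{EqPisier}
\|x\|_{\M_n(L_p(\cM))}=\sup\big\{\|axb\|_{L_p(\M_n\otimes\cM)}\mid a,b\in\M_n,\ \|a\|_{2p},\|b\|_{2p}\leq1\big\}
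\end{equation}
(see \cite[Lemma 1.7]{PisierAst}). With this convention, $L_1(\cM)$ is the opposite of the predual $\cM_*$. Definition \ref{DefBraga} is unaffected if both spaces are replaced by their opposites.

\section{An obstruction for the Schatten classes}\label{SecSchatten}

In this section we prove Theorem \ref{ThmSchatten}; the proof of Theorem \ref{ThmAbsorb} does not depend on it. We call a map $F\colon B_X\to Y$ an \emph{$(L,\eps)$-embedding} if
\[\|x-y\|-\eps\leq\|F(x)-F(y)\|\leq L\|x-y\|+\eps\quad\text{for all }x,y\in B_X.\]

\begin{lemma}\label{LemLocal}
Suppose that $X$ admits a coarse Lipschitz embedding into $Y$, or that the bounded subsets of $X$ almost completely coarsely embed into $Y$. Then there is $L\geq1$ such that $(L,\eps)$-embeddings $B_X\to Y$ exist for all $\eps>0$.
\end{lemma}

\begin{proof}
In the first case, rescale. In the second, let $(f^n)_n$ be as in Definition \ref{DefBraga}, with moduli $\rho$ and $\omega$, and let $\cU$ be a nonprincipal ultrafilter on $\N$. The map
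\[u\colon\ell_\infty(X)\to Y^\cU,\qquad u((x_n)_n)=[(f^n(x_n)-f^n(0))_n],\]
has equi-coarse amplifications, so it is $\R$-linear by \cite[Theorem 1.1]{BCD}. Pick $c$ with $\rho(c)\geq1$. By homogeneity,
\[\lim_\cU\|x_n\|\leq c\|u((x_n)_n)\|\leq c\,\omega(1)\lim_\cU\|x_n\|.\]
Let $L=c\,\omega(1)$. If no $cf^n$ were an $(L,\eps)$-embedding on $B_X$, choosing a violating pair for each $n$ would contradict these inequalities and the linearity of $u$.
\end{proof}

\subsection{The case $p<2$}
Fix $1\leq p<r<2$. The real space $\ell_r$ embeds isometrically into $L_p[0,1]$, so the following suffices.

\begin{proposition}\label{PropSmall}
For each $L\geq1$ there is $\eps>0$ such that there is no $(L,\eps)$-embedding $B_{\ell_r}\to S_p$.
\end{proposition}

\begin{proof}
Suppose this fails for some $L$. We begin with the approximate midpoint method (cf. \cite{KR}). Let $S_p^{(d)}$ be the space of operators $\C^d\to\ell_2$ with the Schatten norm. It is isomorphic to a Hilbert space.

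\begin{claim}\label{ClaimMid}
For each $\eta>0$ there are $d\in\N$ and $f\colon B_{\ell_r}\to S_p^{(d)}$ such that
\[\tfrac12\|x-y\|-\eta\leq\|f(x)-f(y)\|\leq2L\|x-y\|+\eta\quad\text{for all }x,y\in B_{\ell_r}.\]
\end{claim}

\begin{proof}
Let $\delta\in(0,1/3)$, pick $l$ with $(1+\delta)^l>4L$, and let $F$ be an $(L,\eps)$-embedding with $\eps\leq3^{-l}/8$. Call $z$ a \emph{midpoint} of $(x,y)$ if $\|x-z\|$ and $\|y-z\|$ are at most $(1+\delta)\|x-y\|/2$. Call $\|F(x)-F(y)\|/\|x-y\|$ the \emph{stretch} of $(x,y)$.

Start with $x=0$ and $\|y\|=1/4$. Whenever there is a midpoint $z$ for which the stretch of $(x,z)$ or $(z,y)$ exceeds $1+\delta$ times that of $(x,y)$, pass to that pair. Each step multiplies the distance by a factor in $[1/3,2/3]$, so all points involved stay in $B_{\ell_r}$. During the first $l$ steps the stretch lies in $[1/2,2L]$. Hence the process stops in fewer than $l$ steps, at a pair $(x,y)$.

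Put $v=(x-y)/2$, $u=(F(x)-F(y))/2$ and $c=(F(x)+F(y))/2$. Then $\|u\|\leq2L\|v\|$. For each midpoint $z$, the operator $w=F(z)-c$ satisfies $\|u\pm w\|\leq(1+3\delta)\|u\|$. Choose a finite rank projection $P$ with $\|u-PuP\|\leq\delta\|u\|$. Compressing $PuP\pm w$ to its two diagonal blocks and averaging over the sign gives
\[\|PuP\|^p+\|P^\perp wP^\perp\|^p\leq(1+4\delta)^p\|u\|^p.\]
So $\|P^\perp wP^\perp\|\leq CL\delta^{1/p}\|v\|$ for an absolute constant $C$.

Let $\gamma=\delta^{1/r}\|v\|$. For all $z$ in the unit ball of a suitable tail subspace of $\ell_r$, which we identify with $\ell_r$, the point $(x+y)/2+\gamma z$ is a midpoint. Then
\[G(z)=\gamma^{-1}\big(F((x+y)/2+\gamma z)-c\big)\]
is an $(L,\eps/\gamma)$-embedding with $\|P^\perp G(z)P^\perp\|\leq CL\delta^{1/p-1/r}$. Let $f(z)$ be the column with the two entries $G(z)P$ and $G(z)^*P$. Every $w\in S_p$ satisfies $\|w\|\leq\|wP\|+\|w^*P\|+\|P^\perp wP^\perp\|$. Since $\gamma\geq\delta^{1/r}3^{-l}/8$, the claim follows by taking first $\delta$ and then $\eps$ small.
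\end{proof}

Fix $K\in\N$, a multiple $k$ of $K$, and $\eta>0$, and let $f$ be given by Claim \ref{ClaimMid}. For $\bar m=(m_1<\dots<m_k)$, let $h(\bar m)=f(k^{-1/r}\sum_je_{m_j})$.

\begin{claim}
There are an infinite $\bM\subset\N$, mutually orthogonal projections $(Q_m)_{m\in\bM}$ on $\ell_2$, an element $h_0$, and positive $b_1,\dots,b_k\in\M_d$ with the following property. For each $\bar m\subset\bM$, $h(\bar m)$ is within $\eta$ of an element
\[h'(\bar m)=h_0+\sum_{j=1}^kd_j(\bar m),\quad\text{where }d_j(\bar m)=Q_{m_j}d_j(\bar m)\text{ and }d_j(\bar m)^*d_j(\bar m)=b_j.\]
\end{claim}

\begin{proof}
Let $h_k=h$. After a diagonal extraction, the weak limits
\[h_{j-1}(m_1,\dots,m_{j-1})=\lim_mh_j(m_1,\dots,m_{j-1},m)\]
exist. The differences $d_j=h_j-h_{j-1}$ are weakly null in their last variable. Choose the elements of $\bM$ and finite rank projections $Q_m$ inductively. At each step, take $m$ so large that the finitely many differences ending in $m$ are almost annihilated by the earlier projections. Perturb these differences so that they are annihilated exactly. Let $Q_m$ be orthogonal to the earlier projections, have rank at least $d$, and contain the ranges of the perturbed differences.

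By Ramsey's theorem, we may assume that each $|d_j|$ stays as close as we wish to a fixed matrix $b_j^{1/2}$. Write $d_j=u|d_j|$, where $u$ is an isometry into the range of $Q_{m_j}$, and replace $d_j$ by $ub_j^{1/2}$.
\end{proof}

The norm $\Delta=\|h'(\bar m)-h_0\|$ does not depend on $\bar m$. Comparing two disjoint tuples gives $2\Delta\geq1/2-3\eta$.

Let $m_1<m_2<\cdots$ list every other element of $\bM$. For $0\leq i<K$, let
\[\bar m^i=(m_{i+1},\dots,m_{i+k}),\qquad Q^i=\sum_{l\equiv i\ (\mathrm{mod}\ K)}Q_{m_l},\qquad a_i=Q^i(h'(\bar m^i)-h_0).\]
The operators $a_i$ have orthogonal ranges, and $a_i^*a_i=\sum_{K\mid j}b_j$ for all $i$. Hence $\|\sum_ia_i\|=K^{1/2}\|a_0\|$. Let $\bar n$ be obtained from $\bar m^0$ by replacing $m_j$ with its successor in $\bM$ whenever $K$ divides $j$. Then $a_0=Q^0(h'(\bar m^0)-h'(\bar n))$. Finally,
\[h'(\bar m^0)-h_0=\sum_ia_i+\sum_iQ^i\big(h'(\bar m^0)-h'(\bar m^i)\big).\]
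Therefore
\[\Delta\leq K^{1/2}\big(2L(2/K)^{1/r}+3\eta\big)+K\big(2L(2K/k)^{1/r}+3\eta\big).\]
As $r<2$, we reach a contradiction by choosing $K$ large, then $k$ large and $\eta$ small.
\end{proof}

\subsection{The case $p>2$}
Fix $p>2$ and put $q=p/2$. In this subsection, $C$ denotes constants which depend only on $p$.

Let $f$ be a function of finitely many signs $y=(y_v)_v$ with self-adjoint values in $S_p$. Let $\partial_vf(y)=(f(y)-f(y^v))/2$, where $y^v$ is $y$ with the sign $y_v$ reversed. Pisier's inequality for UMD spaces (\cite{NS}) and the noncommutative Khintchine inequality (\cite{LP}) give
\begin{equation}\label{EqPoincare}
\E_y\|f(y)-\E f\|_p^p\leq C\,\E_y\Big\|\sum_v(\partial_vf(y))^2\Big\|_q^q.
\end{equation}
Let $P_tf(y)=\E_\xi f(y\xi)$, where the $\xi_v$ are independent signs of mean $e^{-t}$. The variables $\zeta_v=(\xi_v-e^{-t})/(1-e^{-2t})^{1/2}$ are centered and orthonormal, and $\partial_vP_tf(y)=(e^{2t}-1)^{-1/2}\E_\xi[\zeta_vf(y\xi)]$. So Bessel's inequality gives, for every self-adjoint $a$,
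\begin{equation}\label{EqBessel}
\sum_v(\partial_vP_tf(y))^2\leq t^{-1}\E_\xi(f(y\xi)-a)^2.
\end{equation}
We also use a theorem of Kalton and Randrianarivony (\cite[Theorem 4.2]{KR}). Suppose a map from the increasing $K$-tuples of $\N$ into $\ell_p$ is $c$-Lipschitz for the Hamming metric, where $c>0$. Then the tuples from some infinite subset of $\N$ have an image of diameter at most $3cK^{1/p}$.

\begin{proposition}\label{PropLarge}
For each $L\geq1$ there is $\eps>0$ such that there is no $(L,\eps)$-embedding $B_{L_p[0,1]}\to S_p$.
\end{proposition}

\begin{proof}
Fix $t\in(0,1)$. Choose $K\geq1/t$ with $K^{1/p-1/2}\leq t$, let $\eps=K^{-1/2}\leq t$, and suppose $F$ is an $(L,\eps)$-embedding. The real space $L_p([0,1];\ell_2^K)$ embeds isometrically into $L_p[0,1]$, and $S_p$ embeds $\R$-isometrically into its self-adjoint part. So we may assume that $F$ is defined on the ball of $L_p([0,1];\ell_2^K)$ and has self-adjoint values.

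Let $\cD_m$ be the set of dyadic intervals of length $2^{-m}$. We index signs by the pairs $v=(j,I)$ with $j\leq K$ and $I\in\bigcup_m\cD_m$. For $\bar m\in\N^K$, let
\[x_{\bar m}(y)=K^{-1/2}\sum_{j=1}^K\sum_{I\in\cD_{m_j}}y_{j,I}1_I\otimes e_j,\qquad f_{\bar m}=F\circ x_{\bar m},\qquad h_{\bar m}=P_tf_{\bar m}.\]
Let $G_{\bar m}(y)$ be the column with entries $\partial_vh_{\bar m}(y)$. If $n\leq\min\bar m$ and $A$ is a union of intervals in $\cD_n$, let
\[\Gamma_A(y)=\sum_{j}\sum_{I\subset A}(\partial_{j,I}h_{\bar m}(y))^2.\]
This is additive in $A$, and $\Gamma_{[0,1]}=G_{\bar m}^*G_{\bar m}$.

Since $Kt\geq1$, the moments of the binomial distribution give $\E_\xi\|x_{\bar m}(y\xi)-x_{\bar m}(y)\|^p\leq Ct^{p/2}$. Using \eqref{EqBessel} with $a=f_{\bar m}(y)$, we obtain, for all $y$,
\begin{equation}\label{EqTotal}
\|f_{\bar m}(y)-h_{\bar m}(y)\|_p\leq CL\sqrt t\quad\text{and}\quad\|\Gamma_{[0,1]}(y)\|_q\leq CL^2.
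\end{equation}
Let $f'$ be obtained from $f_{\bar m}$ by setting all $y_{j,I}$ with $I\subset A$ equal to $1$. Applying \eqref{EqBessel} to $f_{\bar m}-f'$ gives, for all $y$,
\begin{equation}\label{EqSmallSet}
\|\Gamma_A(y)\|_q\leq t^{-1}(2L|A|^{1/p}+\eps)^2.
\end{equation}
Reversing all these signs moves $x_{\bar m}(y)$ by $2|A|^{1/p}$. So \eqref{EqTotal}, together with \eqref{EqPoincare} applied in these variables, gives
\begin{equation}\label{EqLower}
|A|^{1/p}\leq CL\sqrt t+C\big(\E_y\|\Gamma_A(y)\|_q^q\big)^{1/p}.
\end{equation}

Next we show that $G_{\bar m}$ is close to having bounded rank. If $\bar m$ and $\bar n$ differ in one coordinate, \eqref{EqBessel} gives $\|G_{\bar m}(y)-G_{\bar n}(y)\|_p\leq3L(tK)^{-1/2}$. The singular value map $S_p\to\ell_p$ is $1$-Lipschitz. Hence
\[\bar m\mapsto\Big(\big(\E_y\,s_i(G_{\bar m}(y))^p\big)^{1/p}\Big)_i\in\ell_p\]
is $3L(tK)^{-1/2}$-Lipschitz. On the increasing tuples from some infinite set $\bM$, its image has diameter at most $9L\sqrt t$. So there is $d\in\N$ such that, for every such $\bar m$, there are projections $P=P(y)$ of rank $d$ with
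\begin{equation}\label{EqRank}
\big(\E_y\|G_{\bar m}(y)P^\perp\|_p^p\big)^{1/p}\leq10L\sqrt t.
\end{equation}

Given $n$, take such a tuple with $m_1\geq n$. Let $A$ be a random set which contains each $I\in\cD_n$ independently with probability $t$. Fix $y$. By \eqref{EqTotal}, we have $\sum_{I\in\cD_n}\tr(P\Gamma_IP)\leq CdL^2$. Let $U$ be the union of those $I\in\cD_n$ with $\tr(P\Gamma_IP)>2^{-n/2}$, so that $|U|\leq CdL^22^{-n/2}$. We have
\[0\leq P\Gamma_AP\leq P\Gamma_UP+tP\Gamma_{[0,1]}P+X_A,\qquad X_A=\sum_{I\in\cD_n,\ I\not\subset U}(1_{\{I\subset A\}}-t)P\Gamma_IP.\]
The operator $X_A$ has rank at most $d$, trace norm at most $CdL^2$, and satisfies $\E_A\|X_A\|_2^2\leq CdL^22^{-n/2}$. By \eqref{EqTotal} and \eqref{EqSmallSet}, it follows that
\[\big(\E_A\|P\Gamma_AP\|_q^q\big)^{1/q}\leq CL^2t+o(1)\quad\text{as }n\to\infty,\]
uniformly in $y$. Also, $\|\Gamma_A\|_q^{1/2}\leq\|P\Gamma_AP\|_q^{1/2}+\|G_{\bar m}P^\perp\|_p$. Take the $L_p$-norm of \eqref{EqLower} with respect to $A$, use \eqref{EqRank}, and let $n\to\infty$. We get $t^{1/p}\leq CL\sqrt t$, which is false for small $t$.
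\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSchatten}]
Combine Lemma \ref{LemLocal} with Propositions \ref{PropSmall} and \ref{PropLarge}.
\end{proof}

\section{Asymptotic isomorphisms}\label{SecAsymp}

We now isolate a class of nonlinear maps which can be added and composed like linear operators.

By a \emph{matrix normed space} we mean a complex Banach space $X$ with norms $\|\cdot\|_{(n)}$ on $\M_n(X)$ such that
\[\max_{i,j}\|x_{ij}\|\leq\|[x_{ij}]\|_{(n)}\leq\sum_{i,j}\|x_{ij}\|.\]
On $L_p(\cM)$ we use the norms of $L_p(\M_n\otimes\cM)$, rather than the operator space norms. Subspaces, direct sums, sums and intersections are normed level by level.

\begin{definition}
Let $X^k$ and $Y^k$, for $k\in\N$, be matrix normed spaces. A sequence of maps $g=(g^k\colon X^k\to Y^k)_k$ is an \emph{asymptotic operator} if
\begin{enumerate}
\item each $g^k$ is uniformly continuous on bounded sets and satisfies $g^k(\lambda x)=\lambda g^k(x)$ for all $\lambda\in\C$,
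\item the \emph{defect} $\sup\{\|g^k(x+y)-g^k(x)-g^k(y)\|\mid x,y\in B_{X^k}\}$ tends to $0$, and
\item the \emph{bound} $|g|=\sup_n\limsup_k\sup\{\|g^k_n(x)\|_{(n)}\mid\|x\|_{(n)}\leq1\}$ is finite.
\end{enumerate}
It is an \emph{asymptotic isomorphism} if, in addition, the maps $g^k$ are bijective and their inverses form an asymptotic operator.
\end{definition}

For each fixed $l$, an asymptotic operator satisfies
\begin{equation}\label{EqAdd}
\Big\|g^k\Big(\sum_{i=1}^lx_i\Big)-\sum_{i=1}^lg^k(x_i)\Big\|\leq o(1)\max_i\|x_i\|\quad\text{as }k\to\infty.
\end{equation}
Sums, direct sums and compositions of asymptotic operators are asymptotic operators, with $|g+h|\leq|g|+|h|$ and $|gh|\leq|g||h|$. When no confusion can arise, we omit the index $k$.

\subsection{Two sources of asymptotic operators}
The first is a uniformly convex variant of the construction of sections in \cite{Kalton} and \cite[Section 4]{Braga}.

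\begin{lemma}\label{LemSection}
Let $Q\colon W\to X$ and $j\colon W\to Y$ be asymptotic operators consisting of linear maps, where each $W^k$ is uniformly convex. Suppose that
\begin{enumerate}
\item there is $C$ such that, for all $k$ and $n$, each $x\in\M_n(X^k)$ equals $Q^k_n(w)$ for some $w$ with $\|w\|_{(n)}\leq C\|x\|_{(n)}$, and
\item the norm of $j^k$ on $\ker Q^k$ tends to $0$.
\end{enumerate}
Let $s^k(x)$ be the element of least norm in $(Q^k)^{-1}(x)$. Then $\sigma=j\circ s$ is an asymptotic operator, and $|\sigma|\leq C|j|$.
\end{lemma}

\begin{proof}
Each $s^k$ is homogeneous. Give $X^k$ the equivalent quotient norm for a moment. For unit vectors $x$ and $y$, we have $\|s(x)+s(y)\|\geq\|x+y\|\geq2-\|x-y\|$. By uniform convexity, $s^k$ is uniformly continuous on the sphere, hence on bounded sets.

For $x,y\in B_X$, the vector $s(x+y)-s(x)-s(y)$ lies in $\ker Q$ and has norm at most $4C$. So the defect of $\sigma$ tends to $0$. If $\|x\|_{(n)}\leq1$ and $w$ is as in (1), the entries of $s_n(x)-w$ lie in $\ker Q$ and have norm at most $2C$. So $\sigma_n(x)=j_n(w)+o(1)$ for each fixed $n$.
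\end{proof}

The second source is the \emph{Mazur map} $m_{p,r}\colon L_p(\cM)\to L_r(\cM)$. It sends $0$ to $0$, and a nonzero element with polar decomposition $x=u|x|$ to
\[m_{p,r}(x)=\|x\|_p^{1-p/r}u|x|^{p/r}.\]
It is homogeneous, it preserves norms and left and right supports, and its inverse is $m_{r,p}$. For $1\leq p,r<\infty$ it is uniformly continuous on bounded sets (\cite{Raynaud,Ricard}). The use of Schwarz's lemma below is familiar from interpolation theory (see \cite{KO}).

\begin{lemma}\label{LemMazur}
If $p_k,r_k\in[1,\infty)$ converge to the same finite limit, then $(m_{p_k,r_k})_k$ is an asymptotic isomorphism of bound $1$.
\end{lemma}

\begin{proof}
Write $p=p_k$, $r=r_k$ and $m=m_{p,r}$. We claim that, for each fixed $l$ and every von Neumann algebra,
\begin{equation}\label{EqMazur}
\sup\Big\{\Big\|\sum_{i=1}^lm(x_i)\Big\|_r\ \Big|\ \sum_{i=1}^lx_i=0,\ \|x_i\|_p\leq1\Big\}\longrightarrow0.
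\end{equation}
This controls the defect. Applied in $\M_n\otimes\cM$ to the relation $x=\sum_{i,j}e_{ij}\otimes x_{ij}$, it also gives $[m(x_{ij})]=m(x)+o(1)$ on the unit ball, so the bound is $1$. By symmetry, the lemma follows.

Suppose first that the common limit exceeds $1$. Write $x_i=\|x_i\|u_ih_i^{1/p}$, where $h_i$ is a positive unit vector of $L_1(\cM)$. Likewise, write a given unit vector of $L_r(\cM)^*$ as $y=vh^{1-1/r}$. The function
\[\varphi(z)=\sum_i\|x_i\|\tr(u_ih_i^zvh^{1-z})\]
is holomorphic and bounded by $l$ on the strip $0<\operatorname{Re}z<1$ (see \cite[Chapter II]{Terp}), and $\varphi(1/p)=0$. By Schwarz's lemma,
\[\Big|\tr\Big(\sum_im(x_i)y\Big)\Big|=|\varphi(1/r)|\leq\frac{l\,|1/p-1/r|}{\min\{1/p,1-1/p\}}.\]
This proves \eqref{EqMazur} in this case.

In general, let $a_i=u_i|x_i|^{1/2}$, $b_i=|x_i|^{1/2}$ and $m'=m_{2p,2r}$, so that $m(x_i)=m'(a_i)m'(b_i)$. In $L_{2p}(\M_l\otimes\cM)$, consider $a=\sum_ie_{1i}\otimes a_i$ and $b=\sum_ie_{i1}\otimes b_i$. Since $ab=0$ and $m'$ preserves supports, $m'(a)m'(b)=0$. By the first case,
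\[m'(a)=\sum_ie_{1i}\otimes m'(a_i)+o(1)\quad\text{and}\quad m'(b)=\sum_ie_{i1}\otimes m'(b_i)+o(1).\]
H\"older's inequality now gives \eqref{EqMazur}.
\end{proof}

\subsection{From asymptotic isomorphisms to nonlinear equivalences}
In the next two results, the spaces do not depend on $k$.

\begin{proposition}\label{PropComplete}
If there is an asymptotic isomorphism $g\colon L_p(\cM)\to L_p(\cN)$, then the bounded subsets of $L_p(\cM)$ and $L_p(\cN)$ are almost completely coarsely equivalent.
\end{proposition}

\begin{proof}
Fix $C>\max\{1,|g|,|g^{-1}|\}$ and $n\in\N$. By \eqref{EqAdd},
\[a\big(g^k_n(x)-g^k_n(y)\big)b=g^k_n\big(a(x-y)b\big)+o(1),\]
uniformly for $a,b\in\M_n$ and $x,y\in\M_n(L_p(\cM))$ in bounded sets. By \eqref{EqPisier}, for large $k$ the operator space norms satisfy
\[\|g^k_n(x)-g^k_n(y)\|\leq C\|x-y\|+1\]
on the ball of radius $Cn+1$. The same holds for the inverse. Let $f^n=g^k$ for such a $k$. Since $f^n(0)=0$, the map $f^n_n$ sends the ball of radius $n$ into the ball of radius $Cn+1$. So on the former ball we also have $\|x-y\|\leq C\|f^n_n(x)-f^n_n(y)\|+1$. The argument for $(f^n)^{-1}$ is the same.
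\end{proof}

The following is a version of the gluing arguments in \cite{Ribe}, \cite[Chapter 10]{BL} and \cite[Section 7]{Kalton}.

\begin{proposition}\label{PropGlue}
Let $X$ and $Z$ be noncommutative $L_p$-spaces. If there is an asymptotic isomorphism $g\colon\ell_p(X)\oplus Z\to Z$, then $X\oplus Z\oplus Z$ is uniformly homeomorphic to $Z\oplus Z$.
\end{proposition}

\begin{proof}
Below, $C$ denotes constants independent of $k$ and $t$. By \eqref{EqAdd}, after passing to a subsequence indexed by $k\geq0$, both $g^k$ and its inverse satisfy
\[\|g^k(x)-g^k(y)\|\leq C\|x-y\|+e^{-2k}\max\{\|x\|,\|y\|\}.\]

Let $V\colon X\oplus_p\ell_p(X)\to\ell_p(X)$ be the shift. Define surjective isometries
\[U_0,U_1\colon X\oplus_p\ell_p(X)\oplus_p\ell_p(X)\to\ell_p(X)\oplus_p\ell_p(X)\]
by $U_0(x,a,b)=(V(x,a),b)$ and $U_1(x,a,b)=(a,V(x,b))$. The map $U_0^{-1}U_1$ permutes coordinates, so it is a product of two isometric involutions. Each such involution $S$ is joined to the identity by the path $\frac12(\Id+S)+\frac12e^{i\pi t}(\Id-S)$. Hence $U_0$ and $U_1$ are joined by a path of linear isomorphisms such that $t\mapsto U_t$ and $t\mapsto U_t^{-1}$ are Lipschitz. Extend it to an even $2$-periodic path.

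For $t\in[k,k+1]$, define a bijection $H_t\colon X\oplus Z\oplus Z\to Z\oplus Z$ as follows. Identify the first copy of $Z$ with $\ell_p(X)\oplus Z$ by whichever of $g^k$ and $g^{k+1}$ has even index, and the second copy by the other one. Under these identifications, made in both the domain and the range, let $H_t=U_t\oplus\Id_{Z\oplus Z}$. At an integer $t=k$, the map involves only $g^k$ and is the identity on the other copy of $Z$. So the two definitions of $H_k$ agree.

The maps $H_t$ are homogeneous, $C^{-1}\|x\|\leq\|H_t(x)\|\leq C\|x\|$, and $(t,x)\mapsto H_t(x)$ is uniformly continuous on bounded sets. For $|s-t|\leq1$, we have
\begin{equation}\label{EqPath}
\|H_t(x)-H_s(y)\|\leq C\|x-y\|+C(|s-t|+e^{-2t})\max\{\|x\|,\|y\|\}.
\end{equation}
The same holds for the inverses. These properties pass to the normalized maps $\hat H_t(x)=\|x\|H_t(x)/\|H_t(x)\|$, where $\hat H_t(0)=0$. The inverse of $\hat H_t$ is the normalization of $H_t^{-1}$.

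Let $t(x)=\log\max\{\|x\|,1\}$ and $\Phi(x)=\hat H_{t(x)}(x)$. Then $\Phi$ is a norm preserving bijection with inverse $y\mapsto\hat H_{t(y)}^{-1}(y)$, and it is uniformly continuous on bounded sets. If $\|x\|\geq2$ and $\|x-y\|\leq1$, then \eqref{EqPath} gives
\[\|\Phi(x)-\Phi(y)\|\leq C\|x-y\|+C/\|x\|.\]
So $\Phi$ is uniformly continuous. The same argument applies to $\Phi^{-1}$.
\end{proof}

\section{The Poisson algebra}\label{SecPoisson}

We pass from semifinite to finite algebras by a Poisson construction (cf. \cite{JungePoisson}). We give the details because the case $p=1$ needs the absolute constant in item \eqref{P3} below. Let $(\cC,\tau)$ be semifinite, and let $\cC_0$ be the union of the corners $e\cC e$ over all projections $e$ of finite trace.

\begin{lemma}\label{LemPoisson}
There are a von Neumann algebra $\cN$ with a faithful normal tracial state $\nu$, and a linear map $J\colon\cC_0\to\bigcap_{q<\infty}L_q(\cN)$, such that
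\begin{enumerate}
\item\label{P1} $\nu(J(x)J(y))=\tau(xy)$ for all $x,y\in\cC_0$,
\item\label{P2} $\|J_n(x)\|_q\leq2\|x\|_q$ for $1\leq q\leq2$ and $x\in\M_n(\cC_0)$, and
\item\label{P3} $\|J_n(x)\|_q\leq2\|x\|_q+C(n,q)\|x\|_2$ for $2<q<\infty$ and $x\in\M_n(\cC_0)$, where $C(n,q)$ is locally bounded in $q$.
\end{enumerate}
If $\cC$ is injective, so is $\cN$.
\end{lemma}

\begin{proof}
For a projection $e$ of finite trace, let $G_e$ be the group of unitaries in $1+e\cC e$. Consider the algebra $\Pi_e=\bigoplus_{k\geq0}(e\cC e)^{\bar\otimes k}$ with the tracial state $\exp(-\tau(e))\sum_k\tau^{\otimes k}/k!$. The representation $u\mapsto\bigoplus_k(eue)^{\otimes k}$ of $G_e$ in $\Pi_e$ has trace
\[\chi(u)=\exp\tau(u-1).\]
So $\chi$ is a positive definite class function on $G=\bigcup_eG_e$. Its GNS representation $\Lambda$ generates a finite von Neumann algebra $(\cN,\nu)$. The predual of $\cN$ is separable, because $L_1(\cC)$ is separable and $\|\Lambda(u)-\Lambda(v)\|_2\to0$ as $\|u-v\|_1\to0$. Since the traces agree on $G_e$, the algebra $\Lambda(G_e)''$ has a trace preserving embedding into $\Pi_e$. If $\cC$ is injective, then so are the finite algebras $\Pi_e$ and their subalgebras. Hence so is $\cN$, which is generated by an increasing net of them.

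For self-adjoint $x\in\cC_0$, define $\lambda(x)$ by $\Lambda(\exp(itx))=\exp(it\lambda(x))$. If $x\in e\cC e$, then in $\Pi_e$ we have $\lambda(x)=\bigoplus_k\sum_{i\leq k}x^{(i)}$, where $x^{(i)}$ is $x$ placed in the $i$-th tensor factor. So $\lambda$ extends to a linear map on $\cC_0$. Let $J(x)=\lambda(x)-\tau(x)1$. For $x\in\M_n(e\cC e)$, the triangle inequality and H\"older's inequality give
\begin{equation}\label{EqParticles}
\|\lambda_n(x)\|_q^q\leq\exp(-\tau(e))\sum_{k\geq1}\frac{k^q\tau(e)^{k-1}}{k!}\|x\|_q^q,\qquad\|\tau_n(x)\|_q\leq\tau(e)^{1-1/q}\|x\|_q.
\end{equation}

For self-adjoint $x$, the characteristic function of $J(x)$ is $\exp\tau(\exp(itx)-1-itx)$. So $J(x)$ is distributed as a compensated Poisson integral, with variance $\tau(x^2)$. Polarization gives \eqref{P1}, and $J_n$ is an isometry on $L_2$. By \eqref{EqParticles}, $J_n$ has norm at most $2$ on $L_1$, and \eqref{P2} follows by interpolation.

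Let $q>2$. The classical Rosenthal inequality for Poisson integrals (see \cite{JMST}), applied to the real and imaginary parts of each entry, gives
\begin{equation}\label{EqCrude}
\|J_n(x)\|_q\leq C'(n,q)(\|x\|_q+\|x\|_2),
\end{equation}
with $C'(n,q)$ locally bounded in $q$. It therefore suffices to show that $\|J_n(x)\|_q\leq2$ when $\|x\|_q=1$ and $\eta=\|x\|_2$ is small enough, locally uniformly in $q$.

Let $x'_{ij}=x_{ij}1_{(1,\infty)}(|x_{ij}|)$. Each entry of $x-x'$ has $L_2$-norm at most $\eta$ and $L_q$-norm at most $\eta^{2/q}$. So $\|J_n(x-x')\|_q\to0$ as $\eta\to0$, by \eqref{EqCrude}. The supremum $e$ of the left and right supports of the $x'_{ij}$ has trace at most $2n^2\eta^2$. So $\|J_n(x')\|_q\leq1+o(1)$, by \eqref{EqParticles}. This proves \eqref{P3}.
\end{proof}

Let $E$ be the adjoint of $J$, defined by $\tau(E(z)x)=\nu(zJ(x))$ for $x\in\cC_0$. By \eqref{P1}, we have $EJ=\Id$. The duality between sums and intersections, together with H\"older's inequality in $\M_n\otimes\cN$, gives the following.

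\begin{corollary}\label{CorPoisson}
There are constants $C_n$, locally bounded in $r$, with the following properties.
\begin{enumerate}
\item For $1<r<2$, the maps $J\colon L_r(\cC)+L_2(\cC)\to L_r(\cN)$ and $E\colon L_r(\cN)\to L_r(\cC)+L_2(\cC)$ satisfy $EJ=\Id$ and
\[\|J_n(y_0+y_1)\|_r\leq2\|y_0\|_r+C_n\|y_1\|_2.\]
Moreover, $E_n(z)=y_0+y_1$ for some $y_0$ and $y_1$ with $\|y_0\|_r\leq2\|z\|_r$ and $\|y_1\|_2\leq C_n\|z\|_r$.
\item For $2<r<\infty$, the maps $J\colon L_r(\cC)\cap L_2(\cC)\to L_r(\cN)$ and $E\colon L_r(\cN)\to L_r(\cC)\cap L_2(\cC)$ satisfy $EJ=\Id$ and
\[\|J_n(y)\|_r\leq2\|y\|_r+C_n\|y\|_2.\]
Moreover, $\|E_n(z)\|_r\leq2\|z\|_r$ and $\|E_n(z)\|_2\leq C_n\|z\|_r$.\qed
\end{enumerate}
\end{corollary}

\section{Nonlinear reduction to finite algebras}\label{SecReduction}

The following is the main technical result of the paper.

\begin{theorem}\label{ThmMain}
Let $\cM$ be a von Neumann algebra with core $\cC$, and let $\cN$ be given by Lemma \ref{LemPoisson}. For every $p\in[1,\infty)\setminus\{2\}$, there is an asymptotic isomorphism between $L_p(\cN)\oplus L_p(\cM)$ and $L_p(\cN)$.
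\end{theorem}

\subsection{Averaging the dual action}
Fix $p\in(1,\infty)\setminus\{2\}$ and an exponent $a\in(1,\infty)$ such that $p$ lies strictly between $a$ and $2$. Let $r=r_k$ lie strictly between $a$ and $p$ and tend to $p$. Put
\[\delta=|1/r-1/p|\quad\text{and}\quad\kappa=1/\log(1/\delta).\]
Then $\kappa\to0$, and $\delta^c/\kappa\to0$ for each $c>0$. Also, $\delta^\delta\to1$ and $\kappa^\delta\to1$. We may assume that $\kappa\leq1$. We abbreviate $L_q(\cC)$ to $L_q$.

The constants implicit in $O(\cdot)$ depend only on $p$ and $a$. The computations on $\cC$ below are valid for every von Neumann algebra, and in particular for $\M_n\otimes\cM$. Hence they hold at all matrix levels with the same constants.

Let $\alpha_t=e^{t/p}\theta_t$. Let $\beta_t=\alpha_{-t}$ if $p<2$, and $\beta_t=\alpha_t$ if $p>2$. The measurable operators fixed by $\beta$ are precisely the elements of $L_p(\cM)$. Since $\|\alpha_ty\|_q=e^{t(1/p-1/q)}\|y\|_q$, there are constants $c,c'>0$ such that
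\[\|\beta_ty\|_2=e^{-ct}\|y\|_2,\qquad\|\beta_ty\|_r=e^{\delta t}\|y\|_r,\qquad\|\beta_ty\|_a=e^{c't}\|y\|_a.\]
On $L_r$ and on $L_2$, define
\[T=2\delta\int_0^\infty e^{-2\delta t}\beta_t\,dt\quad\text{and}\quad D=\Id-T.\]
Then
\begin{equation}\label{EqT}
\|T\|_{L_r\to L_r}\leq2\quad\text{and}\quad\|T\|_{L_2\to L_2}=O(\delta).
\end{equation}
If $A$ is the generator of $\beta$ on either space, then $T=2\delta(2\delta-A)^{-1}$. The generator is invertible, so $D$ has inverse $\Id-2\delta A^{-1}$. Explicitly, the inverses of $D$ on $L_2$ and on $L_r$ are
\[D_2^{-1}=\Id+2\delta\int_0^\infty\beta_t\,dt\quad\text{and}\quad D_r^{-1}=\Id-2\delta\int_{-\infty}^0\beta_t\,dt.\]
For small $\delta$, the operator $D$ and these inverses have norm at most $3$.

The two inverses disagree on $L_r\cap L_2$. For $y$ in this space, let
\[\Sigma y=\int_{-\infty}^0\beta_ty\,dt+\int_0^\infty\beta_ty\,dt\in L_r+L_2.\]
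This element is fixed by $\beta$, so $\Sigma y\in L_p(\cM)$, and
\begin{equation}\label{EqJump}
D_2^{-1}y-D_r^{-1}y=2\delta\,\Sigma y.
\end{equation}
If $x=x_0+x_1$ belongs to $L_p(\cM)$, then $2^{-1/p}\|x\|_p=\mu_2(x)\leq\|x_0\|_a+\|x_1\|_2$, by \eqref{EqMu}. Therefore
\begin{equation}\label{EqSigma}
\|\Sigma y\|_p=O(\|y\|_a+\|y\|_2)\quad\text{for all }y\in L_a\cap L_2.
\end{equation}

\subsection{The case $1<p<2$}
\begin{proposition}\label{PropBelow}
Theorem \ref{ThmMain} holds for $1<p<2$. Moreover, the bounds of the asymptotic isomorphism and of its inverse are at most an absolute constant.
\end{proposition}

\begin{proof}
Here $a<r<p<2$. Let $Y=L_r+L_2$, with the norm
\[\|y\|_Y=\inf\{\|y_0\|_r+\kappa\|y_1\|_2\mid y=y_0+y_1\}.\]

\begin{claim}\label{ClaimKernel}
The map $\iota(x)=\delta^{1/p}x$ is an isomorphism of $L_p(\cM)$ onto the kernel of $D\colon Y\to Y$. Moreover, $|\iota|\leq1$ and $|\iota^{-1}|\leq2$.
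\end{claim}

\begin{proof}
Let $\|x\|_p=1$, and note that $1-r/p=r\delta$. Splitting $x$ at the spectral value $1$ of $|x|$ and using \eqref{EqMu}, we get $\|x\|_Y\leq(r\delta)^{-1/r}+O(1)$. Define $s$ by $s^{1/r-1/2}=\kappa$. The norm $(\int_0^s\mu_t(\cdot)^r\,dt)^{1/r}$ is dominated by both $\|\cdot\|_r$ and $\kappa\|\cdot\|_2$, hence by $\|\cdot\|_Y$. So $\|x\|_Y\geq s^\delta(r\delta)^{-1/r}$. As $s^\delta\to1$, it follows that $\|\iota(x)\|_Y\to p^{-1/p}$, uniformly in $x$.

Clearly $D\iota=0$. Conversely, suppose $D(y_0+y_1)=0$, where $y_0\in L_r$ and $y_1\in L_2$. Then $w=Dy_1=-Dy_0$ lies in $L_r\cap L_2$, and \eqref{EqJump} gives $y_0+y_1=2\delta\,\Sigma w\in L_p(\cM)$.
\end{proof}

\begin{claim}
There is an asymptotic operator $\sigma\colon Y\to Y$ with $D\sigma=\Id$ and $|\sigma|\leq30$.
\end{claim}

\begin{proof}
Let $W=(L_a\cap L_r)\oplus L_2$, with the uniformly convex norm
\[\|(w_0,w_1)\|^2=\|w_0\|_a^2+\|w_0\|_r^2+\kappa^2\|w_1\|_2^2.\]
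Define $Q,j\colon W\to Y$ by
\[Q(w_0,w_1)=w_0+w_1\quad\text{and}\quad j(w_0,w_1)=D_r^{-1}w_0+D_2^{-1}w_1.\]
Then $Dj=Q$, $|Q|\leq2$ and $|j|\leq6$.

Suppose $\|y_0\|_r+\kappa\|y_1\|_2\leq1$. Then $w_0=y_01_{(1,\infty)}(|y_0|)$ has norm at most $1$ in both $L_a$ and $L_r$, and $\|y_0-w_0\|_2\leq1$. So condition (1) of Lemma \ref{LemSection} holds with $C=5$.

If $(-w,w)$ is a unit vector of $\ker Q$, then $\|w\|_a\leq1$ and $\|w\|_2\leq1/\kappa$. By \eqref{EqJump}, \eqref{EqSigma} and Claim \ref{ClaimKernel},
\[\|j(-w,w)\|_Y=2\delta^{1-1/p}\|\iota(\Sigma w)\|_Y=O(\delta^{1-1/p}/\kappa)\longrightarrow0.\]
The claim follows from Lemma \ref{LemSection}.
\end{proof}

Let $G=\iota^{-1}(\Id-\sigma D)\colon Y\to L_p(\cM)$. By the claims, $y\mapsto(Dy,G(y))$ is an asymptotic isomorphism of $Y$ onto $Y\oplus L_p(\cM)$, with inverse $(y,x)\mapsto\sigma(y)+\iota(x)$.

We now transfer this decomposition to $Z=L_r(\cN)$. By Corollary \ref{CorPoisson}, the operator $E\colon Z\to Y$ has norm at most $2+\kappa C_n$ at level $n$. By the same corollary and \eqref{EqT}, the operator $JT\colon Y\to Z$ has norm at most $4+C_nO(\delta/\kappa)$ at level $n$. So $|E|\leq2$ and $|JT|\leq4$. Define asymptotic operators $\Phi\colon Z\to Z\oplus L_p(\cM)$ and $\Psi\colon Z\oplus L_p(\cM)\to Z$ by
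\[\Phi(z)=\big(z-JTEz,\ G(Ez)\big)\quad\text{and}\quad\Psi(w,x)=w+JT\big(\sigma(Ew)+\iota(x)\big).\]

These maps are inverse to each other. Indeed, if $(w,x)=\Phi(z)$, then $Ew=DEz$. So $\sigma(Ew)+\iota(x)=Ez$, and $\Psi(w,x)=z$. Conversely, let $z=\Psi(w,x)$ and $y=\sigma(Ew)+\iota(x)$. Then $Ez=Ew+Ty=Dy+Ty=y$, so $\Phi(z)=(w,x)$.

All the bounds above are absolute. Finally, Lemma \ref{LemMazur} replaces $L_r(\cN)$ by $L_p(\cN)$.
\end{proof}

\subsection{The case $p>2$}
\begin{proposition}\label{PropAbove}
Theorem \ref{ThmMain} holds for $2<p<\infty$.
\end{proposition}

\begin{proof}
Here $2<p<r<a$ and $r-p=\delta pr$. Let $Y=L_r\cap L_2$, with the norm
\[\|y\|_Y=\max\{\|y\|_r,\kappa^{-1}\|y\|_2\}.\]
Let $\pi=\delta^{1-1/p}\Sigma\colon Y\to L_p(\cM)$.

\begin{claim}\label{ClaimCokernel}
We have $|\pi|<\infty$, and $D$ is an isomorphism of $Y$ onto $\ker\pi$ with $|D|,|D^{-1}|\leq3$.
\end{claim}

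\begin{proof}
If $\|y\|_Y\leq1$, then $\Sigma y=x_0+x_1$ with $\|x_0\|_r\leq1/\delta$ and $\|x_1\|_2=O(1)$. Take the $L_r(1,\infty)$-norm of the inequality $\mu_{2t}(\Sigma y)\leq\mu_t(x_0)+\mu_t(x_1)$. By \eqref{EqMu}, we get
\[2^{-1/p}(r\delta)^{-1/r}\|\Sigma y\|_p\leq\|x_0\|_r+\|x_1\|_2=O(1/\delta).\]
So $\|\pi\|=O(1)$. An element $y\in Y$ belongs to $D(Y)$ if and only if $D_2^{-1}y=D_r^{-1}y$. By \eqref{EqJump}, this means that $\pi y=0$. The bounds for $D$ and $D^{-1}$ follow from those on $L_r$ and $L_2$.
\end{proof}

\begin{claim}
There is an asymptotic operator $\sigma\colon L_p(\cM)\to Y$ with $\pi\sigma=\Id$.
\end{claim}

\begin{proof}
Let $W=L_a\cap L_2$, with the uniformly convex norm $(\|w\|_a^2+\|w\|_2^2)^{1/2}$. Let $Q=\Sigma\colon W\to L_p(\cM)$ and $j=\delta^{1/p-1}T\colon W\to Y$. We have $\Sigma D=0$ by Claim \ref{ClaimCokernel}, so $\pi j=Q$. Also, $\|Q\|=O(1)$ by \eqref{EqSigma}.

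Let $w$ be a unit vector of $\ker Q$. Then
\[v=\int_0^\infty\beta_tw\,dt=-\int_{-\infty}^0\beta_tw\,dt\]
has norm $O(1)$ in both $L_2$ and $L_a$, hence in $L_r$. From $D_2^{-1}w=w+2\delta v$ we get $Tw=2\delta Dv$. Therefore
\begin{equation}\label{EqKer}
\|j(w)\|_Y=O(\delta^{1/p}/\kappa)\longrightarrow0.
\end{equation}

Now let $x\in L_p(\cM)$ be a unit vector, and let $w_x=p^{-1}x1_{[1,e]}(|x|)$. By \eqref{EqMu}, we have $\tau(1_{(s,\infty)}(|x|))=s^{-p}$ for $s>0$, so $\|w_x\|_W=O(1)$. Moreover,
\[\beta_tw_x=p^{-1}x1_{[e^{t/p},\,e^{1+t/p}]}(|x|).\]
A number $s>0$ lies in this interval exactly when $p\log s-p\leq t\leq p\log s$. Hence $Qw_x=x$. For the same reason, $Tw_x=x\psi(|x|)$, where $\psi$ vanishes on $(0,1)$ and $0\leq\psi(s)\leq2\delta e^{2\delta p}s^{-2\delta p}$. It follows that $\|Tw_x\|_2=O(\delta)$ and
\[\|Tw_x\|_r=O(\delta)\Big(\int_1^\infty s^{r-2\delta pr-p-1}\,ds\Big)^{1/r}=O(\delta^{1-1/r}).\]
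So $\|j(w_x)\|_Y=O(1)$. Each unit vector of $W$ is the sum of an $O(1)$ multiple of some $w_x$ and an element of $\ker Q$ of norm $O(1)$. With \eqref{EqKer}, this gives $\|j\|=O(1)$. All the hypotheses of Lemma \ref{LemSection} now hold, and the claim follows.
\end{proof}

By the claims, $(y,x)\mapsto Dy+\sigma(x)$ is an asymptotic isomorphism of $Y\oplus L_p(\cM)$ onto $Y$. Its inverse is $y\mapsto(G(y),\pi y)$, where $G=D^{-1}(\Id-\sigma\pi)$.

Let $Z=L_r(\cN)$. By Corollary \ref{CorPoisson} and \eqref{EqT}, the operators $J\colon Y\to Z$ and $TE\colon Z\to Y$ satisfy $|J|\leq2$ and $|TE|\leq4$. Define asymptotic operators $\Psi\colon Z\oplus L_p(\cM)\to Z$ and $\Phi\colon Z\to Z\oplus L_p(\cM)$ by
\[\Psi(z,x)=z-J\big(TEz-\sigma(x)\big)\quad\text{and}\quad\Phi(w)=\big(w+JG(TEw),\ \pi TEw\big).\]

Let $w=\Psi(z,x)$ and $y=TEz-\sigma(x)$. Then $TEw=TEz-Ty=Dy+\sigma(x)$, so $\Phi(w)=(w+Jy,x)=(z,x)$. Conversely, let $(z,x)=\Phi(w)$ and $y=G(TEw)$. Then $TEz=TEw+Ty=y+\sigma(x)$, so $\Psi(z,x)=z-Jy=w$. Thus $\Psi$ is an asymptotic isomorphism, and Lemma \ref{LemMazur} finishes the proof.
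\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Only the case $p=1$ remains. Let $p_k\in(1,2)$ tend to $1$. By Proposition \ref{PropBelow}, there is an absolute constant $C$ with the following property. For each $k$, some term
\[g^k\colon L_{p_k}(\cN)\oplus L_{p_k}(\cM)\to L_{p_k}(\cN)\]
of the asymptotic isomorphism for $p_k$ has, together with its inverse, defect at most $1/k$ and first $k$ amplifications bounded by $C$ on the unit ball. Then $(g^k)_k$ is an asymptotic isomorphism. Composing it with the Mazur maps between the exponents $1$ and $p_k$ gives the result, by Lemma \ref{LemMazur}.
\end{proof}

\subsection{Applications of Theorem \ref{ThmMain}}

\begin{proof}[Proof of Theorem \ref{ThmAbsorb}]
Apply Theorem \ref{ThmMain} to $\ell_\infty(\cM)$. We obtain a finite algebra $\cN_0$ which does not depend on $p$ and is injective if $\cM$ is. Let $X=L_p(\cM)$ and $Z=L_p(\cN_0)$. Then $\ell_p(X)\oplus Z$ is asymptotically isomorphic to $Z$. Since $X\oplus_p\ell_p(X)$ is isometric to $\ell_p(X)$ at all levels, $X\oplus Z$ is asymptotically isomorphic to $Z$ as well. By Proposition \ref{PropGlue}, $X\oplus Z\oplus Z$ is uniformly homeomorphic to $Z\oplus Z$.

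Let $\cN$ be the crossed product of $\overline{\bigotimes}_{\mathbb Z}\big((\cN_0\oplus\cN_0)\bar\otimes\cR\big)$ by the Bernoulli shift. This is a $\mathrm{II}_1$ factor containing $\cN_0\oplus\cN_0$. If $\cM$ is injective, then so is $\cN$, and $\cN\cong\cR$ by Connes' theorem (\cite{Connes}). The trace preserving conditional expectation onto $\cN_0\oplus\cN_0$ gives a decomposition $L_p(\cN)\cong Z\oplus Z\oplus Z'$, with uniform constants at all levels. Hence $L_p(\cM\oplus\cN)=X\oplus L_p(\cN)$ is both uniformly homeomorphic and asymptotically isomorphic to $L_p(\cN)$. Proposition \ref{PropComplete} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmClass}]
Let $\cM$ be an injective factor which is not of type I. By the classification of injective factors, $\cM\cong\cM\bar\otimes\cR$ (see \cite{Connes,Haagerup} and \cite[Chapter XVIII]{Takesaki}). So there is a faithful normal conditional expectation of $\cM$ onto a copy of $\cR$. It gives $L_p(\cM)\cong L_p(\cR)\oplus X'$ for some $X'$, with uniform constants at all levels.

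Taking $\cM=\cR$ and a copy of $\ell_\infty(\cR)$ inside $\cR$ in the same way, we get $L_p(\cR)\cong\ell_p(L_p(\cR))\oplus X''$ for some $X''$. So $L_p(\cR)\cong L_p(\cR)\oplus L_p(\cR)$, and hence $L_p(\cM)\cong L_p(\cM\oplus\cR)$, again with uniform constants. By Theorem \ref{ThmAbsorb} and its proof, $L_p(\cM)$ is uniformly homeomorphic and asymptotically isomorphic to $L_p(\cR)$.

Both of these relations are transitive, and $\cB(\ell_2)$ is the only infinite dimensional factor of type I. With Proposition \ref{PropComplete}, this shows that \eqref{I4} implies \eqref{I1} and \eqref{I3}. Also, \eqref{I1} implies \eqref{I2}.

Finally, if $\cM$ is not of type I, then $L_p(\cM)$ contains a completely isometric copy of $L_p(\cR)$, and hence of $L_p[0,1]$. By Theorem \ref{ThmSchatten}, each of \eqref{I2} and \eqref{I3} implies \eqref{I4}.
\end{proof}

\end{document}
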